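\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Continuity of solutions to the Neumann problem under non-Lipschitz conditions on the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that solutions of $\Delta u=0$, $\partial_\nu u=0$ are continuous up to the boundary of every log-Lipschitz domain in $\mathbb R^n$ if and only if $n\leqslant3$. More precisely, the critical modulus of continuity of the boundary is of the type
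$$
t\exp\Big(\big(\log\tfrac1t\big)^{a}\Big)\quad\text{if } n=3,\qquad t\big(\log\log\tfrac1t\big)^{a}\quad\text{if } n\geqslant4 :
$$
continuity holds for small $a>0$ and fails for larger $a$. For Lipschitz domains with a large constant $L$, the optimal H\"older exponent lies between two negative powers of $\log L$ if $n=3$, and is exponentially small in a power of $L$ if $n\geqslant4$.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\mathbb R^n$, $n\geqslant2$, be the domain above a graph,
\begin{equation}\label{e1.1}
\Omega=\{X=(x,z)\in\mathbb R^{n-1}\times\mathbb R:\ z>\phi(x)\},\qquad |\phi(x)-\phi(x')|\leqslant\omega(|x-x'|).
\end{equation}
We study local solutions of the Neumann problem
\begin{equation}\label{e1.2}
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega .
\end{equation}
The modulus $\omega$ is subject to the conditions
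\begin{equation}\label{e1.3}
\omega(t)/t\geqslant2\ \text{ is non-increasing},\qquad \omega(t)/\sqrt t\ \text{ is non-decreasing}.
\end{equation}
When we give a formula for $\omega$ near zero, $\omega$ is continued as a multiple of $t$. We set
$$
\delta(r):=\omega^{-1}(r),\qquad L(r):=r/\delta(r).
$$
Thus $L(r)\geqslant2$ is non-increasing and $rL(r)$ is non-decreasing. For a Lipschitz domain, $\omega(t)=Lt$ and $L(r)\equiv L$.

Our goal is to find how fast $L(r)$ may grow as $r\to0$ before solutions of \eqref{e1.2} cease to be continuous at the boundary.

Let us recall what is known. Fukushima \cite{Fu} constructed reflecting Brownian motion in an arbitrary bounded domain, but on an abstract compactification. Whether the Euclidean closure can be used instead is a question about boundary continuity of Neumann solutions. A semigroup form of this question is discussed by Biegert and Warma \cite{BW}. Bass and Hsu \cite{BH} obtained bounds for the Neumann heat kernel in H\"older domains. For Lipschitz domains they proved Harnack's inequality up to the boundary and identified the compactification; see also Nittka \cite{Ni}. Continuity is also known for Lipschitz domains with H\"older cusps \cite{FT} and under scale-invariant conditions such as uniformity \cite{GS,DDEMM}. These results do not cover a general log-Lipschitz domain, that is, $\omega(t)=At\log\frac1t$.

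In the Lipschitz case one flattens the boundary and applies the De Giorgi--Nash--Moser theory. The Harnack constant of Bombieri and Giusti \cite{BG} then gives the H\"older exponent $\exp(-\gamma L)$. Applied scale by scale, an estimate of this strength allows only
\begin{equation}\label{e1.4}
L(r)\lesssim\log\log\frac1r .
\end{equation}
For equations with arbitrary measurable coefficients, Guerra \cite{Gu} has recently shown that the exponential dependence on the ellipticity is optimal for every $n\geqslant3$. His examples do not decide the question for \eqref{e1.2}, because the coefficients obtained by flattening a graph are very special. We show that the restriction \eqref{e1.4} is an artifact of the method when $n=3$, and that it is correct up to a power when $n\geqslant4$.

For an open set $O\subset\mathbb R^n$, let $H(O)$ be the closure in $W^{1,2}(\Omega)$ of the functions that vanish outside a compact subset of $O$. These functions need not vanish on $\partial\Omega$.

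\begin{definition}{\rm
A function $u\in W^{1,2}(\Omega\cap O)$ is a weak sub(super)-solution of \eqref{e1.2} in $O$ if
$$
\int_{\Omega\cap O}\nabla u\cdot\nabla\psi\,dX\leqslant(\geqslant)\,0\quad\text{for all non-negative }\psi\in H(O).
$$
It is a weak solution if it is both.}
\end{definition}

Weak solutions are locally bounded up to the boundary (Lemma \ref{l2.1}). Our first result concerns three dimensions.

\begin{theorem}\label{t1}
Let $n=3$, $X_0\in\partial\Omega$, and let $u$ be a bounded weak solution in $B_{4R}(X_0)$. There are absolute constants $\gamma,c>0$ such that for $0<r\leqslant R/2$
\begin{equation}\label{e1.5}
|\nabla u(X_0+re_3)|\leqslant\gamma\,\frac{L(r)^2}{r}\Big(\frac rR\Big)^{c/\log^2L(r)}\osc_{\Omega\cap B_{4R}(X_0)}u .
\end{equation}
In particular, there is an absolute constant $c_0>0$ such that every weak solution in $O$ extends continuously to $\overline\Omega\cap O$, provided that
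\begin{equation}\label{e1.6}
\omega(t)\leqslant t\exp\Big(c_0\big(\log\tfrac1t\big)^{1/3}\Big)\quad\text{for small }t.
\end{equation}
\end{theorem}

The next statement is more elementary. It justifies \eqref{e1.4}, up to a small loss, for non-Lipschitz graphs.

\begin{theorem}\label{t2}
Let $n\geqslant2$ and let $\omega(t)\leqslant t(\log\log\frac1t)^a$ for small $t$, with some $a<1$. Then every weak solution in $O$ extends continuously to $\overline\Omega\cap O$.
\end{theorem}

The following theorem shows that both conditions are of the correct type.

\begin{theorem}\label{t3}
Let either
$$
n\geqslant4,\quad \omega(t)=t\big(\log\log\tfrac1t\big)^{24},\qquad\text{or}\qquad n=3,\quad \omega(t)=t\exp\Big(\big(\log\tfrac1t\big)^a\Big),\quad \tfrac12<a<\tfrac34 .
$$
Then there are a domain \eqref{e1.1} with $0\in\partial\Omega$ and a weak solution $u$ near the origin such that $|u|\leqslant1$ and
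$$
\liminf_{X\to0}u(X)\leqslant-\tfrac12,\qquad\limsup_{X\to0}u(X)\geqslant\tfrac12 .
$$
\end{theorem}

Let $\alpha_n(L)$ be the supremum of those $\alpha\leqslant1$ for which all weak solutions, in all domains \eqref{e1.1} with $\omega(t)=Lt$, are locally of class $C^{0,\alpha}$ up to the boundary.

\begin{theorem}\label{t4}
There is $\gamma=\gamma(n)$ such that for all sufficiently large $L$
$$
\frac1{\gamma\log^2L}\leqslant\alpha_3(L)\leqslant\frac\gamma{\log L},\qquad
e^{-\gamma L}\leqslant\alpha_n(L)\leqslant e^{-L^{1/24}}\quad(n\geqslant4).
$$
\end{theorem}

The bound $e^{-\gamma L}$ is the known consequence of \cite{BG} mentioned above.

\begin{corollary}\label{c1}
{\rm(i)} All weak solutions in all log-Lipschitz domains of $\mathbb R^n$ are continuous up to the boundary if and only if $n\leqslant3$.

{\rm(ii)} Let $D$ be a bounded domain which, near each boundary point and after a rigid motion, coincides with a domain covered by \eqref{e1.6} $(n=3)$ or by Theorem \ref{t2}. Then the Neumann eigenfunctions of $D$ extend continuously to $\overline D$, and the Neumann heat kernel extends continuously to $(0,\infty)\times\overline D\times\overline D$.
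\end{corollary}

We now describe the approach. An upward translation maps $\Omega$ into itself. This gives an inequality of Rellich type, as in Jerison and Kenig \cite{JK}, and from it one expects $\int_{\Omega\cap B_r}|\nabla u|^2=O(r)$. For $n=3$ this is exactly the scale-invariant rate, so that any improvement gives continuity. To obtain one, we compare $u$ with the solutions $u_\zeta$ of
$$
{\rm div}\big(e^{\zeta W}\nabla u_\zeta\big)=0,\qquad |W|\leqslant1,\qquad \partial_zW\approx\frac1{|X|\log L}.
$$
For real $\zeta>0$, the Rellich inequality and Widman's hole filling \cite{Wi} show that $u_\zeta$ gains a power of $r$ of order $\zeta/\log L$. For complex $\zeta$, an $L^p$ estimate with $p\approx|\zeta|^{-2}$ shows that $u_\zeta$ loses a power of order at most $|\zeta|^2$. Estimates of this kind for complex coefficients go back to \cite{CM}; see also \cite{CD}. The gain is linear in $\zeta$ and the loss is quadratic, so the two-constants theorem transfers a gain to $\zeta=0$. The device of embedding an equation in a holomorphic family is familiar from Astala's work \cite{As}.

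In the examples, as in \cite{Gu}, a diffusion moving away from the origin stays for a long time in one of two families of states. Here this effect has to be produced by the shape of the domain alone. We use a chain of rooms and thin tubes which are opened one after another as the height increases. The analysis rests on a Hardy type inequality and on exponential weights in the manner of Agmon \cite{Ag}.

\begin{remark}{\rm
We determine the type of the critical modulus in each dimension, but not the exact value of the exponent $a$. It lies in $[\frac13,\frac12]$ for $n=3$ and in $[1,24]$ for $n\geqslant4$. The exact powers in Theorem \ref{t4} also remain open. We have not tried to optimize the number $24$.}
\end{remark}

Sections 2--5 contain the proofs, in the order of the statements.

\section{Auxiliary solutions with complex weights, proof of Theorem \ref{t1}}

Throughout, $\gamma$ denotes a positive constant which depends only on $n$ and may differ between occurrences. Integrals over subsets of $\mathbb R^n$ are taken over their intersections with $\Omega$, and $B_r:=B_r(0)$.

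\subsection{Auxiliary propositions}

If $f\in W^{1,2}(\Omega)$ vanishes outside a horizontal layer of thickness $d$, then integration from the top of the layer gives, on almost every vertical line,
\begin{equation}\label{e2.1}
\int f^2\,dz\leqslant d^2\int|\partial_zf|^2\,dz .
\end{equation}

\begin{lemma}\label{l2.1}
Let $n\geqslant2$, $X_0\in\overline\Omega$, and let $v\geqslant0$ be a weak sub-solution in $B_r(X_0)$. Then
$$
\esssup_{\Omega\cap B_{r/2}(X_0)}v\leqslant L(r)^\gamma\Big(r^{-n}\int_{B_r(X_0)}v^2\,dX\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
By scaling, let $r=1$ and $L=L(1)$. We have $\delta(h)\geqslant h^2/(2L)$ for $0<h\leqslant2$. Hence, for $X\in\Omega$ and $\xi\in\mathbb R^{n-1}$ with $|\xi|<1$, the curve $h\mapsto X+(h^2\xi/(4L),h)$, $0\leqslant h\leqslant2$, lies in $\Omega$.

Let $f\in H(B_1(X_0))$. Integrating along these curves and averaging in $\xi$, we get
$$
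|f(X)|\leqslant\int_\Omega k(Y-X)|\nabla f(Y)|\,dY,\qquad k(y,h):=\gamma\,(L/h^2)^{n-1}\mathbf 1_{\{|y|<h^2/(4L),\ 0<h<2\}} .
$$
For $q=1+\frac1{4n}$ we have $\|k\|_q\leqslant\gamma L$. By Young's inequality for convolutions,
\begin{equation}\label{e2.2}
\|f\|_{L^{2\kappa}(\Omega)}\leqslant\gamma L\|\nabla f\|_{L^2(\Omega)},\qquad \frac1{2\kappa}=\frac1q-\frac12,\quad\kappa>1 .
\end{equation}
Moser's iteration \cite[\S8.6]{GT} uses only \eqref{e2.2} and test functions from $H(B_1(X_0))$. It gives the required bound with the constant $\gamma L^{\kappa/(\kappa-1)}$. Since $L\geqslant2$, this is at most $L^\gamma$.
\end{proof}

For the rest of this section $n=3$, $X_0=0$, and $u$ is a weak solution in $B_{4R}$ with $|u|\leqslant1$. Testing with $uf^2$ gives
\begin{equation}\label{e2.3}
\int f^2|\nabla u|^2\,dX\leqslant4\int|\nabla f|^2\,dX\quad\text{for bounded }f\in H(B_{4R}),\qquad\text{so that}\quad\int_{B_{2R}}|\nabla u|^2\,dX\leqslant\gamma R .
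\end{equation}
Fix $r\leqslant R/2$ and write $L:=L(r/2)\leqslant2L(r)$. By \eqref{e1.3}, $|\phi(x)|\leqslant\max\{r/2,L|x|\}$. Therefore
\begin{equation}\label{e2.4}
B^t:=B_{t/(4L)}(te_3)\subset\Omega\qquad\text{for }t\geqslant r .
\end{equation}
Let $K\geqslant100$ be an absolute constant to be chosen in Lemma \ref{l2.2}, and set
$$
\ell:=\arsinh(KL),\qquad W(X):=\max\Big\{-1,\min\Big\{1,\frac1\ell\arsinh\frac z{|x|+r}\Big\}\Big\}.
$$
The function $W$ is Lipschitz and non-decreasing in $z$. The set $\{z\leqslant-KL(|x|+r)\}$ does not meet $\Omega$, so
\begin{equation}\label{e2.5}
\partial_zW\geqslant\frac1{\ell(|X|+r)}\quad\text{in }\Omega\setminus\Gamma,\qquad\Gamma:=\{z\geqslant KL(|x|+r)\}.
\end{equation}
For complex $\zeta$ with $|\zeta|<1$, let $u_\zeta\in u+H(B_{2R})$ be the complex-valued solution of
\begin{equation}\label{e2.6}
\int_{B_{2R}}e^{\zeta W}\nabla u_\zeta\cdot\nabla\overline\psi\,dX=0\qquad\text{for all }\psi\in H(B_{2R}).
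\end{equation}
Since ${\rm Re}\,e^{\zeta W}\geqslant e^{-1}\cos1$, inequality \eqref{e2.1} and the Lax--Milgram theorem show that $u_\zeta$ exists and is unique. It depends holomorphically on $\zeta$, and $u_0=u$.

\subsection{Upper bound for real $\zeta$}

\begin{lemma}\label{l2.2}
There is an absolute constant $c_1\in(0,1)$ such that for $0<\zeta<1$
$$
\int_{B_{2r}}|\nabla u_\zeta|^2\,dX\leqslant\gamma\,\frac{\ell}{\zeta}\,r\Big(\frac rR\Big)^{c_1\zeta/\ell}.
$$
\end{lemma}

\begin{proof}
Set $w:=e^{\zeta W}\in[e^{-1},e]$, $v:=u_\zeta$ and
$$
I(\rho):=\int_{B_\rho}\frac{|\nabla v|^2}{|X|+r}\,dX .
$$
The function $v$ minimizes $\int_{B_{2R}}w|\nabla v|^2$ in $u+H(B_{2R})$.

Let $r\leqslant\rho\leqslant R$, and choose $\eta\in C_0^\infty(B_{2\rho})$ with $0\leqslant\eta\leqslant1$, $\eta=1$ in $B_\rho$ and $|\nabla\eta|\leqslant2/\rho$. For small $t>0$ the diffeomorphism $\Phi_t(X):=X+t\eta(X)e_3$ maps $\Omega$ into itself, so $v\circ\Phi_t$ is a competitor. We change variables and enlarge the domain of integration from $\Phi_t(\Omega)$ to $\Omega$. This gives
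$$
\int_{B_{2R}}w|\nabla v|^2dX\leqslant\int_{B_{2R}}(w\circ\Phi_t^{-1})|\nabla v|^2dX+\frac{\gamma t}\rho\int_{B_{2\rho}\setminus B_{\rho-t}}|\nabla v|^2dX .
$$
Here $w-w\circ\Phi_t^{-1}\geqslant0$. Dividing by $t$ and using Fatou's lemma, we obtain
$$
\int_{B_\rho}\partial_zw\,|\nabla v|^2\,dX\leqslant\frac\gamma\rho\int_{B_{2\rho}\setminus B_\rho}|\nabla v|^2\,dX .
$$
By \eqref{e2.5},
\begin{equation}\label{e2.7}
\int_{B_\rho\setminus\Gamma}\frac{|\nabla v|^2}{|X|+r}\,dX\leqslant\gamma\,\frac\ell\zeta\,\big(I(2\rho)-I(\rho)\big).
\end{equation}

It remains to treat $\Gamma$. Let $b^t:=B_{4t/(KL)}(te_3)$. The interior De Giorgi--Nash estimate in the balls \eqref{e2.4} gives, with an absolute $\mu>0$,
$$
\int_{b^t}|\nabla v|^2\,dX\leqslant\gamma K^{-1-2\mu}\int_{B^t}|\nabla v|^2\,dX .
$$
We integrate this with respect to $dt/t^2$ over $r\leqslant t\leqslant\frac32\rho$. A point $X\in\Gamma\cap B_\rho$ belongs to $b^t$ whenever $z\leqslant t\leqslant z(1+\frac1{KL})$, and these $t$ have measure at least $1/(2KLz)$. A point of $B^t$ lies in $B_{2\rho}$ and satisfies $|X|+r\leqslant\gamma z$. For fixed $X$, the set of $t$ with $X\in B^t$ has measure at most $1/(2Lz)$. Hence
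$$
\int_{B_\rho\cap\Gamma}\frac{|\nabla v|^2}{|X|+r}\,dX\leqslant\gamma K^{-2\mu}I(2\rho)\leqslant\frac12I(2\rho),
$$
where the last inequality fixes $K$. Adding \eqref{e2.7}, we arrive at
\begin{equation}\label{e2.8}
I(\rho)\leqslant\gamma\,\frac\ell\zeta\,\big(I(2\rho)-I(\rho)\big),\qquad r\leqslant\rho\leqslant R .
\end{equation}
For $\rho=R$, the minimality of $v$ and \eqref{e2.3} give $I(R)\leqslant\gamma\ell/\zeta$. Inequality \eqref{e2.8} also gives $I(\rho)\leqslant(1+\zeta/(\gamma\ell))^{-1}I(2\rho)$. Iterating from $R$ down to $2r$, we obtain the lemma.
\end{proof}

\subsection{Upper bound for complex $\zeta$}

\begin{lemma}\label{l2.3}
Let $|\zeta|\leqslant\beta\leqslant\frac18$ and $p:=(4\beta)^{-2}$. Then
$$
\Big(R^{-3}\int_{B_{2R}}|u_\zeta|^p\,dX\Big)^{1/p}\leqslant\frac\gamma\beta .
$$
\end{lemma}

\begin{proof}
By scaling, let $R=1$. The function $y:=u_\zeta-u\in H(B_2)$ satisfies
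\begin{equation}\label{e2.9}
\int\nabla y\cdot\nabla\overline\psi\,dX=\int(1-e^{\zeta W})(\nabla y+\nabla u)\cdot\nabla\overline\psi\,dX,\qquad|1-e^{\zeta W}|\leqslant2\beta .
\end{equation}
For $k>0$ set $s:=\min\{|y|,k\}$ and take $\psi=ys^{p-2}$. Then
$$
{\rm Re}\,(\nabla y\cdot\nabla\overline\psi)=s^{p-2}\big(|\nabla y|^2+(p-2)|\nabla s|^2\big)=:\mathcal D,\qquad|\nabla\psi|\leqslant\sqrt p\,s^{p/2-1}\mathcal D^{1/2}.
$$
Since $2\beta\sqrt p=\frac12$, identity \eqref{e2.9} and the Cauchy inequality give
$$
\int\mathcal D\,dX\leqslant J:=\int s^{p-2}|\nabla u|^2\,dX .
$$
The function $f:=s^{p/2}\in H(B_2)$ satisfies $|\nabla f|^2\leqslant\frac p2\mathcal D$. By \eqref{e2.3},
$$
\int s^p|\nabla u|^2\,dX\leqslant4\int|\nabla f|^2\,dX\leqslant2pJ .
$$
The measure $|\nabla u|^2dX$ on $\Omega\cap B_2$ has mass at most $\gamma$. H\"older's inequality for this measure gives $J\leqslant(2pJ)^{1-2/p}\gamma^{2/p}$, that is, $J\leqslant\gamma(2p)^{p/2-1}$. By \eqref{e2.1},
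$$
\int s^p\,dX\leqslant16\int|\nabla f|^2\,dX\leqslant\gamma(2p)^{p/2}.
$$
Letting $k\to\infty$, we get $\|y\|_p\leqslant\gamma\sqrt p$. Since $|u|\leqslant1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Let $\varrho:=r/(4L)$ be the radius of the ball $B^r\subset\Omega\cap B_{2r}$. Let $\chi\in C_0^\infty(B^r)$ be radial about $re_3$, with $\int\chi=1$, $|\chi|\leqslant\gamma\varrho^{-3}$ and $|\nabla\chi|\leqslant\gamma\varrho^{-4}$. For a unit vector $e$ consider the holomorphic function
$$
F(\zeta):=\varrho\int\chi\,\partial_eu_\zeta\,dX=-\varrho\int u_\zeta\,\partial_e\chi\,dX .
$$
By the mean value property, $F(0)=\varrho\,\partial_eu(re_3)$. Lemmas \ref{l2.3} and \ref{l2.2} give, respectively,
\begin{align*}
|F(\zeta)|&\leqslant M_1:=\frac\gamma\beta\Big(\frac{4LR}{r}\Big)^{48\beta^2}&&\text{for }|\zeta|\leqslant\beta,\\
|F(\zeta)|&\leqslant M_2:=\gamma\Big(\frac{L\ell}\beta\Big)^{1/2}\Big(\frac rR\Big)^{c_1\beta/(4\ell)}&&\text{for }\zeta\in[\beta/2,\beta].
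\end{align*}
Let $\sigma\in(0,1)$ be the harmonic measure at $0$ of the slit $[\frac12,1]$ in the slit unit disc. The maximum principle for $\log|F|$ gives $|F(0)|\leqslant M_1^{1-\sigma}M_2^\sigma$. We choose $\beta:=c_1\sigma/(384\,\ell)$, so that $c_1\sigma\beta/(4\ell)=96\beta^2$. Then
$$
|F(0)|\leqslant\gamma\,\ell^2L^{3/4}\Big(\frac rR\Big)^{48\beta^2}.
$$
Since $\varrho=r/(4L)$, $L\leqslant2L(r)$ and $\ell\leqslant\gamma\log L(r)$, this proves \eqref{e1.5}.

Now assume \eqref{e1.6} and set $T:=\log\frac1r$. For $r\leqslant1$ we have $\delta(r)\geqslant r^2/L(1)$. Hence $\log L(r)\leqslant2c_0T^{1/3}$ for small $r$. By Lemma \ref{l2.1} and \eqref{e1.5}, uniformly for $X_0$ in a compact subset of $\partial\Omega\cap O$ and for small $r$,
$$
r|\nabla u(X_0+re_3)|\leqslant C\exp\Big(\Big(4c_0-\frac c{8c_0^2}\Big)T^{1/3}\Big)\leqslant C\exp(-T^{1/3}),
$$
if $c_0$ is small enough. The right-hand side is integrable with respect to $dr/r$. Thus $u(x,\phi(x)+r)$ converges locally uniformly as $r\to0$, and $u$ is continuous up to the boundary. \qed

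\section{Decay of the oscillation, proof of Theorem \ref{t2}}

\begin{lemma}\label{l3.1}
Let $0\in\partial\Omega$ and let $u$ be a bounded weak solution in $B_{8r}$. Set $\rho:=\delta(r)/4$ and $h:=\rho L(\rho)^{-\gamma_0}$, where $\gamma_0=\gamma_0(n)$ is sufficiently large. Then
$$
\osc_{\Omega\cap B_{\rho/2}}u\leqslant\Big(1-\exp\big(-\gamma L(h)\log\tfrac rh\big)\Big)\osc_{\Omega\cap B_{8r}}u .
$$
\end{lemma}

\begin{proof}
We may assume that $\inf u=0$, $\sup u=1$ and $u(2re_n)\geqslant\frac12$. Since $B_{4\rho}(2re_n)\subset\Omega$, the interior Harnack inequality gives $u(x,2r)\geqslant\gamma^{-1}$ for $|x|<\rho$.

Let $|x|<\rho$, $z\leqslant2r$ and $t:=z-\phi(x)\geqslant h$. Then $t\leqslant3r$, and the ball with centre $(x,z)$ and radius $t/(4L(h))\leqslant\delta(t/2)$ lies in $\Omega\cap B_{8r}$. So $(x,z)$ is joined to $(x,2r)$ by a Harnack chain of at most $\gamma L(h)\log\frac rh$ balls. Consequently
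$$
u\geqslant m:=\exp\big(-\gamma L(h)\log\tfrac rh\big)
$$
in $\Omega\cap B_\rho$, outside a set of measure at most $\gamma\rho^{n-1}h$. Lemma \ref{l2.1}, applied to $(m-u)_+$, gives
$$
(m-u)_+\leqslant L(\rho)^\gamma(h/\rho)^{1/2}m\leqslant m/2\quad\text{in }\Omega\cap B_{\rho/2},
$$
if $\gamma_0$ is large. This proves the lemma.
\end{proof}

To prove Theorem \ref{t2}, note that $L(\rho)\leqslant4L(r)^2$, so that $r/h\leqslant L(r)^\gamma$. For small $r$ and $T=\log\frac1r$ we therefore have $L(h)\leqslant\gamma(\log T)^a$ and $\log\frac rh\leqslant\gamma\log\log T$. Since $a<1$, the factor in Lemma \ref{l3.1} is at most $1-T^{-1/2}$.

We iterate along $r_{k+1}:=r_k/(64L(r_k))$. The numbers $T_k=\log\frac1{r_k}$ satisfy $T_{k+1}\leqslant T_k+T_k^{1/2}$. Hence $T_k\leqslant Ck^2$ and $\sum T_k^{-1/2}=\infty$. Thus the oscillation of $u$ at every boundary point is zero. \qed

\section{Discontinuous solutions, proof of Theorem \ref{t3}}

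An example in $\mathbb R^4$ gives an example in every higher dimension if we add variables on which neither $\phi$ nor $u$ depends. So let $n\in\{3,4\}$ and $k:=n-2$, and write $x=(s,y)\in\mathbb R\times\mathbb R^k$.

\subsection{Construction of the domain}

Let $m_0$ be a large integer. We treat three choices of parameters at the same time. The first is needed for Theorem \ref{t4}.
$$
\begin{array}{c|c|c|c|c|c}
&n&m_j&N_j&\lambda_j&\omega(t)/t\\ \hline
{\rm(A)}&4&m_0&m_j^2&m_j^8&m_0^{24}\\
{\rm(B)}&4&\max\{m_0,\lfloor\log j\rfloor\}&m_j^2&m_j^8&(\log\log\frac1t)^{24}\\
{\rm(C)}&3&\max\{m_0,\lfloor\sqrt j\rfloor\}&m_j^4&e^{m_j^2}&\exp((\log\frac1t)^a)
\end{array}
$$
The sequences $m_j,N_j,\lambda_j$ are non-decreasing, and $\lambda_j\geqslant N_j^4$. Starting from $\rho_1=w_1=1$, define
\begin{equation}\label{e4.1}
\begin{gathered}
\rho_{j+1}:=\frac{\rho_j}{\lambda_j},\qquad w_{j+1}^k:=\frac{w_j^k}{\lambda_jN_j^4},\qquad d_j^k:=\frac{w_{j+1}^k}{\lambda_j},\\
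h_j:=N_j\rho_j,\qquad H_j:=N_jh_{j-1},\qquad\theta_j:=1+\frac1{m_j}.
\end{gathered}
\end{equation}
Then
\begin{equation}\label{e4.2}
d_j\leqslant w_{j+1}\leqslant\rho_{j+1},\qquad\theta_jh_j\leqslant h_{j-1},\qquad H_j\leqslant N_j^2\lambda_j\rho_j,\qquad(d_j/w_j)^kH_j^2\leqslant\rho_j^2 .
\end{equation}
Let $\varepsilon_0>0$ be a small absolute constant, to be fixed in Lemma \ref{l4.2}. If $m_0$, and then $j_0$, are large enough, then for $j\geqslant j_0$
\begin{gather}
\omega(d_j)\geqslant H_j,\qquad|m_i-m_j|\leqslant1\ \text{ if }|i-j|\leqslant m_j+2,\label{e4.3}\\
\log L(\rho_{j+1})\leqslant\varepsilon_0m_j\log\lambda_j\leqslant\varepsilon_0^2N_j .\label{e4.4}
\end{gather}
Indeed, in cases (A) and (B) we have $w_j=\rho_j$, $H_j/d_j\leqslant m_j^{24}$, $d_j\leqslant e^{-j}$ and $L(\rho_{j+1})\leqslant\gamma m_j^{24}$. In case (C), $\log(1/\rho_j)$ is comparable to $j^2$ and $\log(H_j/d_j)\leqslant\gamma j\log j$. Moreover $\log L(\rho_{j+1})\leqslant\gamma j^{2a}$, while $m_j\log\lambda_j=m_j^3$ is comparable to $j^{3/2}$. It remains to use $\frac12<a<\frac34$.

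Set $s_j:=\sum_{i\geqslant j}2N_i\rho_i$ and $I_j:=[s_{j+1},s_j]$. We may assume that $s_{j_0}<1$ and $H_{j_0}<1$. We call $\{s\in I_j\}$ the $j$-th \emph{stage}, and use on it the coordinate $\xi:=(s_j-s)/\rho_j\in[0,2N_j]$, which increases towards the origin.

For $j\geqslant j_0$, the $j$-th stage contains the following cylinders $Z\subset\mathbb R^{n-1}$, called \emph{pieces}. Each has an opening height $b(Z)$.
$$
\begin{array}{llll}
\text{tubes}&T_{j,l}:=\{2l\leqslant\xi\leqslant2l+2,\ |y|\leqslant d_j\},&b=0,&0\leqslant l<N_j,\\[2pt]
\text{rooms}&P_{j,l}:=\{2l\leqslant\xi\leqslant2l+1,\ |y|\leqslant w_j\},&b=lh_j,&0\leqslant l<N_j,\\[2pt]
\text{gates}&Q_{j,l}:=\{2l-1\leqslant\xi\leqslant2l,\ |y|\leqslant w_j\},&b=lh_{j-1}/\theta_j,&1\leqslant l<N_j .
\end{array}
$$
We add the mirror images of all pieces under $s\mapsto-s$, with the same opening heights. Let ${\rm d}$ be the distance given by the norm $\max\{|s|,|y|\}$, and define
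$$
\phi(x):=\inf_Z\big\{b(Z)+\omega({\rm d}(x,Z))\big\}.
$$
By \eqref{e1.3}, $\omega$ is subadditive, so \eqref{e1.1} holds. The function $\phi$ is non-negative and even in $s$, and $\phi(0)=0$.

A piece is \emph{open} at height $z$ if $b(Z)<z$. The section $\Omega_z:=\{x:\phi(x)<z\}$ is the union of the cylinders
$$
Z^z:=\{x:\ {\rm d}(x,Z)<\delta(z-b(Z))\}
$$
over the open pieces.

Let $0<z<H_i$ and $i>j_0$. By \eqref{e4.3}, $\delta(z)\leqslant d_i\leqslant\rho_{i+1}$. So the only pieces of other stages whose enlargements can reach the $i$-th stage are $P_{i+1,0}$, $T_{i+1,0}$ and the last tube of stage $i-1$. Within the $i$-th stage, the contributions of the last two lie in $P^z_{i+1,0}$ and $P^z_{i,0}$, respectively. Hence
\begin{equation}\label{e4.5}
\Omega_z\cap\{s\in I_i\}\ \subset\ P^z_{i+1,0}\ \cup\bigcup_{Z\text{ open, of stage }i}Z^z,\qquad0<z<H_i .
\end{equation}

\subsection{Hardy type inequality}

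Let $\pi_j(s)$ be the continuous function on $I_j$ which equals $l$ for $2l-\frac13\leqslant\xi\leqslant2l+\frac43$, $0\leqslant l\leqslant N_j$, and is linear in between. On the $j$-th stage set
$$
\sigma_j(s,z):=\max\Big\{\min\Big\{\frac z{h_j},\pi_j(s)\Big\},\ \frac{\theta_jz}{h_{j-1}}\Big\},\qquad G_j:=\Omega\cap\Big\{s\in I_j,\ \sigma_j<\frac{N_j}8\Big\}.
$$
Heuristically, reflecting Brownian motion enters the $j$-th stage along the tubes at some height $lh_j$ and is caught by the room $P_{j,l}$. It rises in this room until the gate $Q_{j,l}$ opens, and then passes to stage $j-1$. The function $\sigma_j$ records the number $l$, which is divided by $\theta_j$ at each passage. The proofs below do not rely on this picture.

Choose $j_1$ so that $j-m_j-2\geqslant j_0$ for all $j\geqslant j_1$. Fix $j\geqslant j_1$, write $m,N,\lambda$ for $m_j,N_j,\lambda_j$, and consider the block of stages $|i-j|\leqslant m$. Define $\Theta_i$ by $\Theta_j=1$ and $\Theta_{i-1}=\theta_i\Theta_i$. Since $m_0$ is large, \eqref{e4.3} gives
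\begin{equation}\label{e4.6}
\tfrac13\leqslant\Theta_i\leqslant3,\qquad\Theta_{j-m}\geqslant2,\qquad\tfrac45N<N_i<\tfrac54N,\qquad\lambda_i\leqslant\lambda^2 .
\end{equation}
On the block set
$$
\Psi:=\min\{\Theta_i\sigma_i,\,N/5\}\ \text{ for }s\in I_i,\qquad U:=\Omega\cap\{\Psi<N/5\}.
$$
At an interface $s=s_i$, both $\Theta_i\sigma_i$ and $\Theta_{i-1}\sigma_{i-1}$ equal $\Theta_{i-1}z/h_{i-1}$ if $z\leqslant N_{i-1}h_{i-1}$. Otherwise both exceed $N/5$. So $\Psi$ is Lipschitz for $z\geqslant0$, and $|\nabla\Psi|\leqslant\gamma/\rho_i$ on the $i$-th stage. In the part of $U$ lying in the $i$-th stage we have $\sigma_i<N_i-1$, and hence $z<H_i$.

\begin{lemma}\label{l4.1}
If $f\in W^{1,2}(\Omega)$ vanishes outside $U$, then
$$
\int_U|\nabla\Psi|^2f^2\,dX\leqslant\gamma\int_\Omega|\nabla f|^2\,dX .
$$
The constant $\gamma$ does not depend on $j$ or on the parameters.
\end{lemma}

\begin{proof}
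For cylinders $S\subset B\subset\mathbb R^{n-1}$ and $g\in W^{1,2}(B)$, the Poincar\'e inequality in $B$ gives
\begin{align}
\int_Sg^2\,dx&\leqslant2\frac{|S|}{|B|}\int_Bg^2\,dx+\gamma({\rm diam}\,B)^2\int_B|\nabla g|^2\,dx,\label{e4.7}\\
\int_Bg^2\,dx&\leqslant\gamma\frac{|B|}{|S|}\Big(\int_Sg^2\,dx+({\rm diam}\,B)^2\int_B|\nabla g|^2\,dx\Big).\label{e4.8}
\end{align}
We apply these to $g=f(\cdot,z)$. Let $\mathcal E_i:=\int_{\{s\in I_i\}}|\nabla f|^2dX$. By \eqref{e2.1},
\begin{equation}\label{e4.9}
\int_{\{s\in I_i\}}f^2\,dX\leqslant H_i^2\mathcal E_i .
\end{equation}

\emph{Step 1: tubes passing through open rooms.} Let $z>lh_i$ and $S:=T_{i,l}\cap P_{i,l}$. Using \eqref{e4.7} with $B=P_{i,l}$ and then \eqref{e4.8} with $B=T_{i,l}$, we get
$$
\int_{T_{i,l}}f^2\,dx\leqslant\gamma\Big(\frac{d_i}{w_i}\Big)^k\int_{P_{i,l}}f^2\,dx+\gamma\rho_i^2\int_{P_{i,l}\cup T_{i,l}}|\nabla f|^2\,dx .
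$$
By \eqref{e4.9} and the last inequality in \eqref{e4.2},
\begin{equation}\label{e4.10}
\sum_l\int_{lh_i}^\infty\int_{T_{i,l}}f^2\,dx\,dz\leqslant\gamma\rho_i^2\mathcal E_i .
\end{equation}

\emph{Step 2: all tubes.} We integrate $\partial_sf$ along the tubes, starting from $T_{i,0}$, and use the term $l=0$ of \eqref{e4.10}. Since $I_i$ has length $2h_i$, this gives
\begin{equation}\label{e4.11}
\int_0^\infty\int_{|y|<d_i}f^2(s,y,z)\,dy\,dz\leqslant\gamma h_i\mathcal E_i\quad\text{for every }s\in I_i,
\end{equation}
and therefore
\begin{equation}\label{e4.12}
\sum_l\int_0^\infty\int_{T_{i,l}}f^2\,dx\,dz\leqslant\gamma h_i^2\mathcal E_i .
\end{equation}

\emph{Step 3: rooms joined by open gates.} For $z>0$, let $l(z)$ be the largest $l<N_i$ with $lh_{i-1}<\theta_iz$. The rooms and gates of stage $i$ with indices $l\leqslant l(z)$ are open at height $z$. Together they form the cylinder
$$
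\mathcal B_i(z):=\{0\leqslant\xi\leqslant2l(z)+1,\ |y|\leqslant w_i\}.
$$
Let $S:=\{0\leqslant\xi\leqslant1,\ |y|\leqslant d_{i-1}\}\subset P_{i,0}$. This cylinder continues the last tube of stage $i-1$. By \eqref{e4.11} for that stage, at $s=s_i$,
$$
\int_0^\infty\int_Sf^2\,dx\,dz\leqslant\gamma\rho_ih_{i-1}\mathcal E_{i-1}+\gamma\rho_i^2\mathcal E_i .
$$
By \eqref{e4.1}, $|\mathcal B_i(z)|/|S|\leqslant2N_i\lambda_{i-1}$. Also $\lambda_{i-1}\rho_i=\rho_{i-1}$ and $N_i\leqslant2N_{i-1}\leqslant\lambda_{i-1}$. So \eqref{e4.8} gives
\begin{equation}\label{e4.13}
\int_0^\infty\int_{\mathcal B_i(z)}f^2\,dx\,dz\leqslant\gamma N_i\lambda_{i-1}\big(\rho_ih_{i-1}\mathcal E_{i-1}+N_i^2\rho_i^2\mathcal E_i\big)\leqslant\gamma h_{i-1}^2(\mathcal E_{i-1}+\mathcal E_i).
\end{equation}

\emph{Step 4: the gradient of $\Psi$.} Let $Z$ be a piece of stage $i$, where $j-m\leqslant i\leqslant j+m+1$, and let $0<z<H_i$. Set
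$$
q(Z,z):=\begin{cases}\rho_i^{-2},&Z=T_{i,l}\text{ and }z>lh_i,\\ h_i^{-2},&Z\text{ is any other tube},\\ h_{i-1}^{-2},&Z\text{ is a room or a gate contained in }\mathcal B_i(z).\end{cases}
$$
In all other cases set $q=0$. We claim that
\begin{equation}\label{e4.14}
|\nabla\Psi(x,z)|^2\leqslant\gamma\sum_Zq(Z,z)\mathbf 1_{Z^z}(x)\qquad\text{a.e. in }U .
\end{equation}
We use \eqref{e4.5} and the fact that the pieces are enlarged by less than $\rho_i/3$. At almost every point of the $i$-th stage where $\nabla\Psi\ne0$, one of three cases occurs.

(a) $\theta_iz/h_{i-1}<\pi_i(s)<z/h_i$ and $l<\pi_i(s)<l+1$ for some $l$. Then $s$ is in the middle third of the gap $2l+1\leqslant\xi\leqslant2l+2$, and no gate is open in this gap. So $x\in T_{i,l}^z$ with $z>lh_i$, while $|\nabla\Psi|\leqslant\gamma/\rho_i$.

(b) $z/h_i<\pi_i(s)$. Then $|\nabla\Psi|\leqslant\gamma/h_i$ and $z<N_ih_i\leqslant H_{i+1}$. On the enlargement of an open room or gate with index $l$ we would have $\pi_i(s)\leqslant l<z/h_i$, which is impossible. So $x$ lies in an enlarged tube or in $P^z_{i+1,0}$. In both cases $q\geqslant h_i^{-2}$.

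(c) $\pi_i(s)<\theta_iz/h_{i-1}$. Then $|\nabla\Psi|\leqslant\gamma/h_{i-1}$ and $\xi<2l(z)+\frac53$. The gate with index $l(z)+1$ is not open. So $x$ lies in an enlarged tube or in the enlargement of a room or gate contained in $\mathcal B_i(z)$. In both cases $q\geqslant h_{i-1}^{-2}$.

This proves \eqref{e4.14}.

Finally, let $Z$ be a piece of stage $i$ with $q(Z,z)\ne0$. Then $|Z^z|\leqslant\gamma|Z|$, ${\rm diam}\,Z^z\leqslant\gamma\rho_i$ and $q\leqslant\rho_i^{-2}$. By \eqref{e4.8},
$$
q(Z,z)\int_{Z^z}f^2\,dx\leqslant\gamma q(Z,z)\int_Zf^2\,dx+\gamma\int_{Z^z}|\nabla f|^2\,dx .
$$
For fixed $z$, these sets $Z^z$ have bounded overlap. We sum over $Z$, integrate in $z$, and use \eqref{e4.14}, \eqref{e4.10}, \eqref{e4.12} and \eqref{e4.13}. This proves the lemma.
\end{proof}

\subsection{Propagation of positivity}

\begin{lemma}\label{l4.2}
Let $u\geqslant0$ be a weak super-solution in $O:=\{0<s<1,\ |z|<1\}$, and let $\mu_j:=\essinf_{G_j}u$. Then
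$$
\mu_j\geqslant\big(1-\lambda_j^{-m_j/4}\big)\mu_{j-m_j},\qquad j\geqslant j_1 .
$$
\end{lemma}

\begin{proof}
We keep the notation of the previous subsection and may assume that $\mu_{j-m}>0$. The function $v:=(1-u/\mu_{j-m})_+$ is a sub-solution with $0\leqslant v\leqslant1$. By \eqref{e4.6}, the part of $U$ in stage $j-m$ lies in $G_{j-m}$. So $v$ vanishes there.

Let $\chi(s)$ be linear on $I_{j+m}$, with $\chi(s_{j+m+1})=0$ and $\chi=1$ for $s\geqslant s_{j+m}$. For a small absolute constant $\tau>0$, set on the block
$$
g:=\chi(s)\,\min\{1,\,N/5-\Psi\}\,e^{-\tau(\Psi-N/7)_+},\qquad f:=vg .
$$
When extended by zero, $f$ belongs to $W^{1,2}(\Omega)$ and vanishes outside $U$, and $vg^2\in H(O)$. Testing with $vg^2$, we obtain
$$
\int|\nabla f|^2dX\leqslant\int_Uv^2|\nabla g|^2dX\leqslant2\tau^2\int_Uf^2|\nabla\Psi|^2dX+4\int_U\Big(|\chi'|^2+e^{-2\tau(N/5-N/7-1)}|\nabla\Psi|^2\Big)dX .
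$$
By Lemma \ref{l4.1} we can fix $\tau$ so that the first term on the right is absorbed.

By \eqref{e4.5} and \eqref{e4.2}, the part of $U$ in the $i$-th stage has measure at most $\gamma N_i\rho_i^{n-1}H_i\leqslant\gamma\lambda^4\rho_i^n$. Both $|\chi'|$ and $|\nabla\Psi|$ are at most $\gamma/\rho_{j+m}$, and $\chi'$ is supported in $I_{j+m}$. Moreover,
$$
\lambda^{-2m}\rho_j\leqslant\rho_{j+m}\leqslant\lambda^{-m}\rho_j,\qquad\rho_{j-m}\leqslant\lambda^m\rho_j .
$$
Hence, using \eqref{e4.4} with $\varepsilon_0$ small,
\begin{equation}\label{e4.15}
\int|\nabla f|^2\,dX\leqslant\gamma\lambda^4\rho_j^{n-2}\big(\lambda^{-m}+\lambda^{8m}e^{-N/\gamma}\big)\leqslant\gamma\lambda^{4-m}\rho_j^{n-2}.
\end{equation}

Let $X_0\in G_j$ and $r:=\rho_{j+1}=\rho_j/\lambda$. The ball $B_r(X_0)$ meets only the stages $j-1$, $j$ and $j+1$. In $\Omega\cap B_r(X_0)$ we have $\Psi\leqslant N/8+\gamma<N/7$, so that $f=v$ there. Since $H_{j-1}\leqslant\lambda^3\rho_j$, Lemma \ref{l2.1} together with \eqref{e4.9} and \eqref{e4.15} gives
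$$
\esssup_{\Omega\cap B_{r/2}(X_0)}v^2\leqslant L(r)^\gamma r^{-n}H_{j-1}^2\int|\nabla f|^2\,dX\leqslant L(r)^\gamma\lambda^{14-m}\leqslant\lambda^{-m/2}.
$$
In the last step we used \eqref{e4.4} with $\varepsilon_0$ small and $m_0$ large. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

The set $\Omega':=\Omega\cap\{|s|<1,\ z<1\}$ is bounded and symmetric in $s$. We minimize $\int_{\Omega'}|\nabla u|^2dX$ among the functions in $W^{1,2}(\Omega')$ that equal $\sgn s$ for $|s|\geqslant s_{j_1}$. Truncation at the levels $\pm1$ does not increase the energy, so a minimizer exists by weak compactness. Replacing it by its odd part in $s$, and then by $\sgn s\cdot\min\{|u|,1\}$, we may assume that $u$ is odd in $s$ and that $0\leqslant u\leqslant1$ for $s>0$.

The function $u$ is a weak solution near the origin. It is also a super-solution in $O$, because $\min\{u+t\psi,1\}$ is a competitor for every $t>0$ and every non-negative $\psi\in H(O)$. We have $\mu_j=1$ for $j_0\leqslant j<j_1$. Iterating Lemma \ref{l4.2}, we obtain
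\begin{equation}\label{e4.16}
\mu_j\geqslant\prod_{i=j_1}^j\big(1-\lambda_i^{-m_i/4}\big),\qquad j\geqslant j_1 .
\end{equation}
In cases (B) and (C), $\lambda_i^{-m_i/4}\leqslant i^{-2}$ for large $i$. If $j_1$ is chosen large, then $\mu_j\geqslant\frac12$ for all $j\geqslant j_1$. The sets $G_j$ have positive measure and shrink to the origin, and $u\leqslant-\frac12$ on their mirror images. This proves Theorem \ref{t3}. \qed

\section{H\"older exponents and the heat kernel, proof of Theorem \ref{t4} and Corollary \ref{c1}}

\subsection{Proof of Theorem \ref{t4}}

Let $n=3$ and $\alpha:=c/\log^2L$. By \eqref{e1.5}, $|\nabla u|\leqslant C(z-\phi(x))^{\alpha-1}$ locally near the boundary. Two nearby points $X,Y\in\Omega$ are joined by raising both by $(1+L)|X-Y|$ and connecting the raised points by a segment. Integration along this path gives $|u(X)-u(Y)|\leqslant C|X-Y|^\alpha$. This is the lower bound.

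For the upper bound take $\phi(x):=L\,{\rm dist}(x,\{|x_2|\leqslant|x_1|\})$. Then $\Omega$ is a cone over a Lipschitz domain $\Sigma\subset\mathbb S^2$. Let $\vartheta$ be the angular distance to $e_3$. On $\Sigma\cap\{x_1=0\}$ we have $\vartheta\leqslant\sqrt2/L$. Therefore
$$
f:=\sgn x_1\cdot\min\Big\{1,\frac{\log_+(L\vartheta/2)}{\log(L/2)}\Big\}
$$
belongs to $W^{1,2}(\Sigma)$. It has mean zero, and $\int_\Sigma f^2\geqslant\gamma^{-1}$ and $\int_\Sigma|\nabla f|^2\leqslant\gamma/\log L$. So the first positive Neumann eigenvalue $\nu$ of $\Sigma$ is at most $\gamma/\log L$. If $f_1$ is a corresponding eigenfunction and $\alpha>0$ solves $\alpha(\alpha+1)=\nu$, then $|X|^\alpha f_1(X/|X|)$ is a weak solution. Hence $\alpha_3(L)\leqslant\gamma/\log L$.

Let $n\geqslant4$. The change of variables $(x,z)\mapsto(x,(z-\phi(x))/L)$, followed by even reflection, turns \eqref{e1.2} into a symmetric divergence-form equation with ellipticity ratio $\Lambda\leqslant\gamma L^2$. By \cite{BG}, its Harnack constant is at most $\exp(\gamma\sqrt\Lambda)$. This gives the lower bound.

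For the upper bound we use case (A) with $m_0=\lfloor L^{1/24}\rfloor$. Set $\lambda:=m_0^8$ and $\varepsilon:=m_0^{-2m_0}$. By \eqref{e4.16}, $u\geqslant(1-\varepsilon)^j$ on $G_j$, and $G_j\subset B_{C\lambda^{-j}}$. Since $u$ is odd in $s$, it can be of class $C^{0,\alpha}$ near the origin only if $\alpha\log\lambda\leqslant-\log(1-\varepsilon)$. Thus $\alpha_n(L)\leqslant\varepsilon\leqslant\exp(-L^{1/24})$ for large $L$. \qed

\subsection{Proof of Corollary \ref{c1}}

A log-Lipschitz modulus satisfies \eqref{e1.6} and exceeds $t(\log\log\frac1t)^{24}$ for small $t$. So (i) follows from Theorems \ref{t1} and \ref{t3}. The case $n=2$ is reduced to $n=3$ by adding a variable.

We turn to (ii). By \eqref{e2.2} and a partition of unity, $W^{1,2}(D)\subset L^{2\kappa}(D)$ with $\kappa>1$. It is standard \cite[Corollary 2.4.3 and Theorem 2.1.4]{Da} that the Neumann eigenfunctions $f_i$ are then bounded, and that the expansion $\sum_ie^{-\nu_it}f_i(X)f_i(Y)$ of the heat kernel converges uniformly for $t\geqslant t_0>0$. It remains to show that an eigenfunction $f$ with eigenvalue $\nu$ is continuous at a boundary point. We take this point as the origin of local coordinates.

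For small $r$ write $f=u+y$, where $y\in H(B_r)$ satisfies
$$
\int\nabla y\cdot\nabla\psi\,dX=\nu\int f\psi\,dX\quad\text{for all }\psi\in H(B_r).
$$
Then $u$ is a weak solution in $B_r$, so it has a limit at the origin. Let $M:=\nu\|f\|_\infty$ and $b:=\frac M2\big(4r^2-(z+r)^2\big)$, which is non-negative in $B_r$. Integration by parts on vertical lines shows that
$$
\int\nabla b\cdot\nabla\psi\,dX\geqslant M\int\psi\,dX\quad\text{for non-negative }\psi\in H(B_r).
$$
Taking $\psi=(\pm y-b)_+$, we get $|y|\leqslant b\leqslant2Mr^2$. Thus the oscillation of $f$ at the origin is at most $4Mr^2$ for every small $r$, and so it is zero. \qed

\end{document}
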